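\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BA}{\mathbb A}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CH}{\mathcal H}\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}\newcommand{\CZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\fn}{\mathfrak n}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Kl}{\mathrm{Kl}}\newcommand{\conv}{\mathrm{conv}}
\newcommand{\LS}{\mathbf{LS}}\newcommand{\Ram}{\mathbf{R}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
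\theoremstyle{remark}\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Kloosterman Sums and the Ramanujan Conjecture for Chevalley Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ramanujan--Selberg conjecture for the generic spectrum of Chevalley groups is equivalent to the smooth Linnik--Selberg conjecture for the Kloosterman sums of the longest Weyl element. The equivalence preserves exponents, and no other Weyl element enters. We also prove unconditional cancellation in sums over the moduli, beyond the Weil bound on average, for $\Sp_4$, for $G_2$ and for every simple group of rank at least three. As an application, Selberg's $3/16$ theorem is extended to all Chevalley groups, and the resulting bound is improved for $F_4$, $E_6$, $E_7$ and $E_8$.
\end{abstract}

\subjclass[2020]{Primary: 11L05, 11F70; Secondary: 11F72, 22E46}
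\keywords{Kloosterman sums, Linnik--Selberg conjecture, Ramanujan conjecture, Bessel distributions}

\maketitle
\tableofcontents

\section{Introduction}

\subsubsection{Kloosterman sums}

Kloosterman sums entered the spectral theory of automorphic forms as a way to attack the Ramanujan conjecture. In rank one, the conjecture amounts to cancellation in their sums over the moduli. This paper proves the same in every rank.

Let $G$ be a semisimple and simply connected Chevalley group of rank $l$, with Borel subgroup $B=AN$ and Weyl group $W$. Let $\dot w_0\in G(\BZ)$ represent the longest element. Denote by $\Delta=\{\alpha_1,\dots,\alpha_l\}$ the simple roots and by $\omega_1,\dots,\omega_l$ the fundamental weights, numbered as in Bourbaki, and put $\rho=\sum\omega_i$. Let $\fa=X_*(A)\otimes\BR$. For $t\in A(\BR)$ we write $t^\mu=e^{\langle\mu,\log|t|\rangle}$, and we put
\[A^+=\{a\in A(\BR)^\circ:\ \alpha_i(a)\ge1\text{ for all }i\}.\]
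The relation $\mu\le\mu'$ on $\fa^*$ means that $a^\mu\le a^{\mu'}$ on $A^+$.

Fix a generic character $\psi$ of $N(\BQ)\backslash N(\BA)$ and a function $\phi\in C_c^\infty(G(\BA_f))$. Let $q$ be an integer such that, for $p\nmid q$, the character $\psi$ is unramified at $p$ and $\phi$ has the factor $1_{G(\BZ_p)}$. We call $m\in A(\BQ)\cap A^+$ an \emph{index} if all $\alpha_i(m)$ are integers prime to $q$. The Kloosterman sum is
\[\Kl(t;m)=\iint_{N(\BA_f)^2}\phi(n\dot w_0tn')\,\psi(n)\,\psi(mn'm^{-1})\,dn\,dn',\qquad t\in A(\BQ).\]
Its \emph{moduli} are the numbers $c_i=\omega_i(t)$. They have bounded denominators when the sum is nonzero, and $t^\rho=|c_1\cdots c_l|$. We abbreviate $\Kl(t)=\Kl(t;1)$. For $f\in C_c^\infty(A(\BR))$, consider
\[\CL(a,m)=\sum_{t\in A(\BQ)}\frac{\Kl(t;m)}{|c_1\cdots c_l|}\,f\Bigl(\frac t{am}\Bigr),\qquad a\in A^+.\]
Here $|c_i|\asymp X_i:=\omega_i(am)$, and the condition $a\in A^+$ defines the Linnik range. Put $Y=X_1\cdots X_l$. For $m=1$ the trivial bound is $Y^{1+\varepsilon}$. Square-root cancellation inside each Kloosterman sum would give $Y^{1/2+\varepsilon}$, and this bound is true (Lemma~\ref{lem:weil}). The \emph{smooth Linnik--Selberg conjecture} predicts square-root cancellation in the sum over the moduli as well: $\CL(a,m)\ll Y^\varepsilon$.

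\begin{example}
For $G=\SL_2$ and level one, $\CL$ is a sum
\[\sum_c\frac{S(1,\pm n^2;c)}{c}\,f\Bigl(\frac cX\Bigr),\qquad X\ge n.\]
Selberg \cite{Sel65} deduced the eigenvalue bound $3/16$ for congruence groups by applying the Weil bound to such sums. The passage from the spectrum back to the sums is due to Kuznetsov \cite{Kuz80}; see also \cite{DI82,GS83,ST09}.
\end{example}

The extension of Selberg's method to $\GL_n$ was the aim of Bump, Friedberg and Goldfeld \cite{BFG88}, of Friedberg \cite{Fri87} and of Stevens \cite{Ste87}. In their work the spectrum is governed by the Kloosterman sums of all relevant Weyl elements together. Cogdell, Li, Piatetski-Shapiro and Sarnak \cite{CLPS91} treated $\SO(n,1)$. For $\SL_3(\BZ)$, Buttcane \cite{But13} obtained cancellation in sums over the moduli from the Kuznetsov formula.

For general groups, the work so far concerns individual sums. The trivial bound is due to D\k abrowski and Reeder \cite{DR98}. Power savings were found for $\GL_n$ by Blomer and Man \cite{BM22} and by Linn \cite{Lin24}, for $G_2$ by Cai, Liu, Yang and Yang \cite{CLYY26}, and for all split groups by Cai, Chai, Liu and Yang \cite{CCLY26}. Such bounds do not detect cancellation between different moduli.

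\subsubsection{Main results}

By a \emph{generic discrete} representation we mean an irreducible subrepresentation $\pi$ of $L^2(G(\BQ)\backslash G(\BA))$ with a nonzero $\psi$-Whittaker coefficient for some generic $\psi$. Globally generic cuspidal representations are of this kind. A place $v$ is \emph{good} for $\pi$ if $v=\infty$, or if $\pi_v$ is $G(\BZ_v)$-spherical and $\psi$ can be taken unramified at $v$. Let $\nu(\pi_v)\in\fa^*$ be the dominant exponent of $\pi_v$ in the Langlands classification. It is $0$ exactly when $\pi_v$ is tempered, and it is $\rho$ for the trivial representation.

\begin{defn}
Let $\mu\in\fa^*$ be dominant.
\begin{itemize}
\item $G$ satisfies $\LS(\mu)$ if for all $\psi,\phi,q,f$ and $\varepsilon>0$ one has $\CL(a,m)\ll(am)^{\mu+\varepsilon\rho}$, uniformly in $a\in A^+$ and in the index $m$.
\item $G$ satisfies $\Ram(\mu)$ if $\nu(\pi_v)\le\mu$ for every generic discrete $\pi$ and every place $v$ good for $\pi$.
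\end{itemize}
We write $\LS_\infty(\mu)$ and $\Ram_\infty(\mu)$ for the same statements restricted to $m=1$ and to $v=\infty$.
\end{defn}

For $I\subset\Delta$, let $G_I$ be the derived group of the standard Levi subgroup attached to $I$. It is again a simply connected Chevalley group, and its exponents lie in $\fa^*$.

\begin{thm}\label{thm:main}
Let $\mu$ be dominant. Assume that for every $I\subsetneq\Delta$, the exponents of the generic discrete representations of $G_I$ at good places lie in the convex hull $\conv(W\mu)$. Then
\[\LS(\mu)\iff\Ram(\mu).\]
If the assumption is made only at the real place, then $\LS_\infty(\mu)\iff\Ram_\infty(\mu)$.
\end{thm}

Taking $\mu=0$ and arguing by induction on the rank, we obtain

\begin{cor}
The smooth Linnik--Selberg conjecture holds for all the groups $G_I$, $I\subset\Delta$, if and only if all their generic discrete representations are tempered at all good places.
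\end{cor}

Our second result is unconditional and allows arbitrary coefficients.

\begin{thm}\label{thm:bilinear}
Let $i,j,k$ be distinct nodes of the Dynkin diagram, with $j$ joined to both $i$ and $k$. Let $X_1,\dots,X_l\ge1$, put $Y=X_1\cdots X_l$, and let $\beta_1,\dots,\beta_l$ be functions on $\BQ$ bounded by $1$. Then
\[\sum_{X_h\le|c_h|\le2X_h}\beta_1(c_1)\cdots\beta_l(c_l)\frac{\Kl(t)}{|c_1\cdots c_l|}
\ll_{\psi,\phi,\varepsilon}Y^{1/2+\varepsilon}\Bigl(\frac1{X_i}+\frac1{X_j}+\frac1{X_k}+\frac{X_j}{X_iX_k}\Bigr)^{1/2}.\]
\end{thm}

If $X_h=\omega_h(a)$ with $a\in A^+$, then $X_i^2\ge\alpha_i(a)X_j$ and $X_k^2\ge\alpha_k(a)X_j$. So for simple $G$ of rank at least three, the theorem saves a power over $Y^{1/2}$ on every closed subcone of the interior of $A^+$. Through Theorem~\ref{thm:main} it has spectral consequences.

\begin{thm}\label{thm:gap}
Let $\pi$ be a generic discrete representation of $G$. Then $\nu(\pi_\infty)\le\rho/2$. Moreover,
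\[\nu(\pi_\infty)\le\tfrac12(\rho-\omega_4)\ \text{ for }G=F_4,\qquad
\nu(\pi_\infty)\le\tfrac12(\rho-\omega_6)\ \text{ for }G=E_6,E_7,E_8.\]
\end{thm}

For $\SL_2$ the first assertion is Selberg's theorem. No condition is put on the $K$-types of $\pi_\infty$. In the opposite direction, spectral information gives the following.

\begin{thm}\label{thm:SpG2}
For $G=\Sp_{2n}$ one has $\CL(a,m)\ll X_n^{\vartheta+\varepsilon}$ with $\vartheta=\frac12-\frac1{(2n+1)^2+1}$. For $G=G_2$ one has $\CL(a,1)\ll\bigl(X_1^{5/4}+X_2^{3/4}\bigr)Y^\varepsilon$.
\end{thm}

On the ray $\alpha_1(a)=\dots=\alpha_l(a)=X$, the exponents of $X$ in the bounds for $\CL(a,1)$ are as follows.
\[
\begin{array}{c|cccccc}
 &\Sp_4&G_2&F_4&E_6&E_7&E_8\\ \hline
\text{trivial}&7/2&8&55&78&399/2&620\\
\text{Weil on average}&7/4&4&55/2&39&399/4&310\\
\text{this paper}&12/13&15/4&47/2&35&347/4&268
\end{array}
\]
The conjectured exponent is $0$, and we prove neither of the two equivalent conjectures. Theorem~\ref{thm:gap} is of interest mainly for exceptional groups and nonspherical $\pi_\infty$. For classical groups functoriality gives more, and for spherical components so does the classification of the generic unitary dual \cite{BC09}.

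\subsubsection{The proof}

We write $\CL(a,m)$ as a sum of finitely many matrix coefficients of Poincar\'e series, using a real test function supported in the open Bruhat cell. In the Linnik range, the left and right derivatives of this test function are no larger than the function itself. The implication $\Ram\Rightarrow\LS$ then follows from an operator norm estimate in the style of Cowling, Haagerup and Howe \cite{CHH88}.

The converse is harder. A test function supported in the open cell is never positive definite, so the contribution of one representation might cancel against infinitely many others. We exclude this in two steps.
\begin{itemize}
\item A finite positive combination of Bessel functions grows at least as fast as the matrix coefficients of each representation in it (Lemma~\ref{lem:bessel}).
\item If the weight is the $n$-th convolution power of a fixed bump, the spectrum outside a finite set \emph{independent of $n$} contributes an exponentially small amount (Lemma~\ref{lem:localize}).
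\end{itemize}
What remains is an exponential polynomial in $n$, whose growth can be read off term by term.

For Theorem~\ref{thm:bilinear} we fix all moduli except $c_i$ and $c_k$. Stevens' trick, as developed in \cite{Ste87,CLYY26}, writes the Kloosterman sum as an average of products of rank one sums, one for each node. Since the Dynkin diagram has no cycles, only the factor at $j$ involves both variables, and we get a bilinear form.

\section{Kloosterman sums as matrix coefficients}

\subsection{Poincar\'e series}

Write $[H]=H(\BQ)\backslash H(\BA)$, let $R$ be the regular representation on $L^2([G])$, and put $F^*(g)=\overline{F(g^{-1})}$. For $F\in C_c(G(\BA))$, the Poincar\'e series
\[P_F(g)=\int_{[N]}\sum_{\gamma\in G(\BQ)}F(g^{-1}\gamma n)\psi(n)\,dn\]
is continuous and compactly supported on $[G]$. We have $R(F')P_F=P_{F'*F}$, and $\langle u,P_F\rangle$ is the Whittaker coefficient of $R(F^*)u$. Let $\CH\subset L^2([G])$ be the closed span of the $P_F$, and let $\CH=\CH_{\rm disc}\oplus\CH_{\rm cont}$ be its decomposition into discrete and continuous spectrum.

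The constituents of $\CH_{\rm disc}$ are generic. The Whittaker coefficient of an Eisenstein series is a Jacquet integral of a Whittaker coefficient of the inducing form. By Langlands' spectral decomposition \cite{MW95}, $\CH_{\rm cont}$ is therefore a direct integral of representations unitarily induced from generic discrete representations of proper Levi subgroups. Restricting the inducing forms to the derived group, we get:
\begin{equation}\label{eq:cont}
\parbox{0.85\textwidth}{the exponents of $\CH_{\rm cont}$ at $\infty$, and of its spherical part at $p\nmid q$, are $W$-conjugate to exponents at good places of generic discrete representations of the groups $G_I$, $I\ne\Delta$.}
\end{equation}

Let $K_f$ be a principal congruence subgroup, of level a power of $q$, under which $\phi$ is bi-invariant. Let $e$ be its idempotent. A parametrix for an elliptic operator gives a finite decomposition $\delta_1=\sum_sD_s*\eta_s$ of the Dirac mass on $G(\BR)$, with $D_s\in U(\fg)$ and $\eta_s\in C_c(G(\BR))$. Put $x_s=P_{\eta_s\otimes e}$. For a bounded operator $S$ on $\CH$ commuting with $G(\BR)$, define a distribution on $G(\BR)$ by
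\begin{equation}\label{eq:KS}
\CK_S(F)=\sum_{s,s'}\bigl\langle S\,R(D_{s'}^**F*D_s)x_s,\ x_{s'}\bigr\rangle .
\end{equation}
It satisfies $\CK_S(F_2^**F_1)=\langle SP_{F_1\otimes e},P_{F_2\otimes e}\rangle$, so it is $(N(\BR),\psi)$-equivariant on both sides. Hence, for $F$ supported in the open cell $N\dot w_0AN$, it depends only on the orbital integral
\[O(F)(t)=t^\rho\iint_{N(\BR)^2}F(n\dot w_0tn')\psi(nn')\,dn\,dn'.\]
Fix $\eta\in C_c^\infty(N(\BR))$ with $\int\eta\psi=1$. For $\Phi\in C_c^\infty(A(\BR))$ put
\[F_\Phi(n\dot w_0tn')=\eta(n)\,\Phi(t)t^{-\rho}\,\eta(n').\]
Then $O(F_\Phi)=\Phi$, and we write $\CK_S(\Phi)$ for $\CK_S(F_\Phi)$.

An index is a product $m=\prod_{p\nmid q}\kappa_p(p)$ with dominant cocharacters $\kappa_p$. Let $V_\kappa$ be the representation of the dual group with highest weight $\kappa$. Let $T_m$ be the spherical Hecke operator whose adjoint has Satake transform $\prod_p\operatorname{tr}V_{\kappa_p}$. Denote by $m_q$ the image of $m$ in $\prod_{p\mid q}A(\BZ_p)$, and put $\phi_m(g)=\phi(gm_q)$. There are only finitely many distinct functions $\phi_m$.

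\begin{lem}\label{lem:identity}
We have $\CL(a,m)=\CK_S\bigl(f(\cdot\,a^{-1})\bigr)$ with $S=R(\phi_m)T_m$.
\end{lem}

\begin{proof}
Only the open cell contributes to the Whittaker coefficient of $P_{F_\Phi\otimes\phi}$. Unfolding gives
\[\CK_{R(\phi)}(\Phi)=\int_{[N]}P_{F_\Phi\otimes\phi}(n)\psi(n)^{-1}dn=\sum_{t\in A(\BQ)}\Kl(t)\,t^{-\rho}\,\Phi(t),\]
which is the case $m=1$. In general, conjugating $n'$ by $m$ shows that $\Kl(tm;m)(tm)^{-\rho}$ is $t^{-\rho}$ times the Kloosterman sum of index $1$ for the function $g\mapsto m^\rho\phi(gm)$. By the Casselman--Shalika formula \cite{CS80}, a Whittaker function $\mathcal W$ on $G(\BA_f)$ which is spherical outside $q$ satisfies $m^\rho\mathcal W(m)=(T_m^*\mathcal W)(m_q)$. So the Poincar\'e series attached to $m^\rho\phi(\cdot\,m)$ is $T_m$ applied to the one attached to $\phi_m$.
\end{proof}

\subsection{An operator norm}

Let $K$ be the standard maximal compact subgroup of $G(\BR)$ and $\Xi$ the Harish-Chandra function. For an irreducible unitary representation $\tau$ of $G(\BR)$, the exponent $\nu(\tau)$ is the smallest dominant $\mu$ such that all $K$-finite matrix coefficients are $O(a^{\mu-\rho+\varepsilon\rho})$ on $A^+$ for every $\varepsilon>0$; see \cite[Chapter IV]{BW00}. One has $-w_0\nu(\tau)=\nu(\tau)$.

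For a closed $G(\BR)$-stable subspace $\CH'\subset\CH$, put
\[\theta(\lambda)=\sup_\tau\max_{w\in W}\langle w\nu(\tau),\lambda\rangle,\qquad\lambda\in\fa,\]
where $\tau$ runs over the representations in a direct integral decomposition of $\CH'$. This is a $W$-invariant seminorm, and we view it as a bi-$K$-invariant function on $G(\BR)$. For a positive function $w$ on $A(\BR)$, put
\[\|\Phi\|_{d,w}=\sum_\partial\int_{A(\BR)}|\partial\Phi(t)|\,w(t)\,dt,\]
where $\partial$ runs over the monomials of degree at most $d$ in a basis of $\fa$.

\begin{prop}\label{prop:norm}
There is an integer $d$ with the following property. Let $C\subset A(\BR)$ be compact, let $\Phi$ be supported in $CA^+$, and let $S$ vanish on the orthogonal complement of $\CH'$. Then
\[\CK_S(\Phi)\ll\|S\|\,\|\Phi\|_{d,\,e^{\theta(t)}t^{\varepsilon\rho}},\]
with a constant independent of $S$, $\CH'$ and $\Phi$.
\end{prop}

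\begin{proof}
Let $\pi_0$ be the representation on $L^2(G(\BR)/B(\BR))$. We first show, following \cite{CHH88}, that
\begin{equation}\label{eq:CHH}
\|R(F)|_{\CH'}\|\le\|\pi_0(|F|e^\theta)\|,\qquad F\in C_c(G(\BR)).
\end{equation}
It is enough to treat one $\tau$. Let $w=e^{\theta+\varepsilon|\cdot|}$, where $|\cdot|$ is the Euclidean norm on $\fa$. By Kostant's convexity theorem, $w$ is submultiplicative on $G(\BR)$. It is also invariant under inversion. A $K$-finite vector $x$ satisfies $\langle\tau(g)x,x\rangle\ll\Xi(g)w(g)$. Since $\Xi$ is a matrix coefficient of $\pi_0$,
\[\langle\tau(F^**F)^nx,x\rangle\ll_x\int\bigl((|F|w)^**(|F|w)\bigr)^{*n}\,\Xi\le\|\pi_0(|F|w)\|^{2n}.\]
Taking $2n$-th roots and using the density of such $x$, we get $\|\tau(F)\|\le\|\pi_0(|F|w)\|$. Letting $\varepsilon\to0$ proves \eqref{eq:CHH}.

By a partition of unity and the Sobolev inequality, we may assume that $\Phi$ is supported in $aC'$ with $a\in A^+$ and $C'$ a fixed compact set, and estimate in terms of the supremum norms of its derivatives. In the coordinates $n\dot w_0tn'$, the coefficients of the left and right invariant vector fields are polynomials in $n$, $n'$ and the $\alpha_i(t)^{-1}$. Indeed, moving a root vector for $-\alpha<0$ across $\dot w_0t$, from either side, turns it into a positive root vector multiplied by $\alpha(t)^{-1}$. These coefficients are bounded on the support of $F_\Phi$.

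Thus $D_{s'}^**F_\Phi*D_s$ is $O(a^{-\rho})$ times a $C^d$-norm of $\Phi$. It is supported in a bi-$K$-invariant set of volume $O(a^{2\rho})$, on which $\Xi\ll a^{-\rho+\varepsilon\rho}$ and $e^\theta\ll e^{\theta(a)}$. For bi-$K$-invariant $F\ge0$ one has $\|\pi_0(F)\|=\int F\,\Xi$. The proposition follows from \eqref{eq:KS} and \eqref{eq:CHH}.
\end{proof}

\begin{proof}[Proof of $\Ram(\mu)\Rightarrow\LS(\mu)$]
By $\Ram(\mu)$ and \eqref{eq:cont}, we have $e^{\theta(a)}\le a^\mu$ on $A^+$ for $\CH'=\CH$. In the same way
\[\|T_m|_\CH\|\le\prod_p\dim V_{\kappa_p}\cdot p^{\langle\mu,\kappa_p\rangle}\ll m^{\mu+\varepsilon\rho}.\]
Now apply Lemma~\ref{lem:identity} and Proposition~\ref{prop:norm}. For $m=1$ only the real place is used.
\end{proof}

\section{From Kloosterman sums to the spectrum}

Throughout this section, $\lambda\in\fa$ is regular dominant and $a_s=\exp(s\lambda)$.

\subsection{Bessel functions}

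Let $\tau$ be an irreducible unitary $\psi$-generic representation of $G(\BR)$. It has a Whittaker distribution vector $\xi_\tau$, unique up to scalars \cite{Sha74}. Its Bessel distribution is $J_\tau(F)=\langle\tau(F)\xi_\tau,\xi_\tau\rangle$. On the open cell, $J_\tau(F)=\int j_\tau\,O(F)\,dt$ for a distribution $j_\tau$ on $A(\BR)$.

Let $\CZ$ be the centre of $U(\fg)$, and $\chi_\tau$ the infinitesimal character of $\tau$. For $z\in\CZ$ one has $O(z*F)=L_zO(F)$, where $L_z$ is a quantum Toda operator. Its coefficients are polynomials in the $\alpha_i(t)^{-1}$, and its constant part is given by the Harish-Chandra image of $z$. So $j_\tau$ solves the Toda system, which is holonomic with regular singularities along $\alpha_i^{-1}=0$; see \cite{Kos79,Has82}. It follows that $j_\tau$ is a function, with a convergent expansion
\begin{equation}\label{eq:expansion}
j_\tau(t)=\sum_\chi p_{\tau,\chi}(\log|t|)\,t^\chi,\qquad\chi\in\fa^*_{\mathbb C},
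\end{equation}
on each component of $A(\BR)$ for large $|\alpha_i(t)|$. Here the $p_{\tau,\chi}$ are polynomials. Each exponent $\chi$ is obtained by subtracting simple roots from a leading exponent, and the leading exponents are, up to sign, Harish-Chandra parameters of $\chi_\tau$.

The derivatives of $F_{f(\cdot a^{-1})}$ have $L^1$-norm $O(a^\rho)$ for $a\in A^+$, so all exponents satisfy $\operatorname{Re}\chi\le\rho$. Consequently:
\begin{equation}\label{eq:bounded}
\parbox{0.85\textwidth}{if $j_\tau$ has an exponent with $\operatorname{Re}\langle\chi,\lambda\rangle\ge-c$ and $|\operatorname{Im}\chi|\le c$, then $\chi_\tau$ is bounded in terms of $c$ and $\lambda$.}
\end{equation}

Let $\sigma(\tau,\lambda)$ be the infimum of the $\sigma$ such that
\[a_s^\rho\,\langle\tau(a_s)x,y\rangle=O(e^{\sigma s})\quad(s\to\infty)\qquad\text{for all smooth vectors }x,y.\]
It is finite, because the $K$-finite matrix coefficients have nonzero asymptotic expansions. By the same expansions, if $\mu$ is dominant and $\sigma(\tau,\lambda)\le\langle\mu,\lambda\rangle$ for all regular dominant $\lambda$, then $\nu(\tau)\le\mu$.

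\begin{lem}\label{lem:bessel}
Let $\tau_1,\dots,\tau_r$ be pairwise inequivalent and let $w_1,\dots,w_r>0$. Then $j=\sum w_ij_{\tau_i}$ has an exponent $\chi$ with $\operatorname{Re}\langle\chi,\lambda\rangle\ge\max_i\sigma(\tau_i,\lambda)$.
\end{lem}

\begin{proof}
Let $\Pi$ be the space of smooth vectors of $\bigoplus\tau_i$, and let $\xi=\sum\sqrt{w_i}\,\xi_{\tau_i}$. Denote by $N^-$ the opposite of $N$, with Lie algebra $\fn^-$. Put
\[V=\{\Pi(F)\xi:\ F\in C_c^\infty(N^-AN)\},\]
where all groups stand for their real points. We claim that
\begin{equation}\label{eq:onto}
\Pi=V+\fn^-\Pi.
\end{equation}
The subspace $\fn^-\Pi$ is closed and of finite codimension, by the comparison theorem \cite{HT98}. Let $\ell$ be a continuous $N^-$-invariant functional vanishing on $V$. The distribution $F\mapsto\ell(\Pi(F)\xi)$ is left $N^-$-invariant, right $(N,\psi)$-equivariant and supported off $N^-AN$. On any other Bruhat cell, the stabilizer of a point in $N^-\times N$ acts unipotently on the transverse derivatives, and the character is nontrivial on it. By Bruhat theory the distribution is zero; compare \cite{CHM00}. Since the $\tau_i$ are inequivalent, the vectors $\Pi(F)\xi$ with $F\in C_c^\infty(G(\BR))$ are dense in $\Pi$. Hence $\ell=0$, which proves \eqref{eq:onto}. Translating, we also get $\Pi=\dot w_0^{-1}V+\fn\Pi$.

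Let $\sigma=\max_i\sigma(\tau_i,\lambda)$. Let $\sigma'$ be the maximum of $\operatorname{Re}\langle\chi,\lambda\rangle$ over the exponents of $j$, or $-\infty$ if $j=0$. For $x=\Pi(F_1)\xi\in V$ and $y=\dot w_0^{-1}\Pi(F_2)\xi\in\dot w_0^{-1}V$,
\[\langle\Pi(a_s)x,y\rangle=\sum_iw_iJ_{\tau_i}(F_2^**\delta_{\dot w_0a_s}*F_1).\]
For large $s$ the test function is supported on elements $n\dot w_0tn'$ with $n$, $n'$ and $ta_s^{-1}$ bounded. Its $L^1$-norm is bounded. The Haar measure on the open cell is $t^{2\rho}dn\,dt\,dn'$, so $\sum w_iJ_{\tau_i}$ is given there by the function $\psi(nn')j(t)t^{-\rho}$. Therefore $a_s^\rho\langle\Pi(a_s)x,y\rangle\ll e^{(\sigma'+\varepsilon)s}$.

On the other hand, for a positive root $\alpha$ and root vectors $E_{\pm\alpha}$,
\[\langle\Pi(a_s)E_{-\alpha}x,y\rangle=-a_s^{-\alpha}\langle\Pi(a_s)x,E_{-\alpha}y\rangle,\qquad
\langle\Pi(a_s)x,E_\alpha y\rangle=-a_s^{-\alpha}\langle\Pi(a_s)E_\alpha x,y\rangle\]
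for all $x,y\in\Pi$. With \eqref{eq:onto} this gives $\sigma\le\max\{\sigma',\sigma-\min_i\langle\alpha_i,\lambda\rangle\}$. As $\sigma$ is finite, $\sigma\le\sigma'$.
\end{proof}

\subsection{Localization by convolution powers}

Let $b\ge0$ be a smooth function of integral $1$, with compact support in the interior of $A^+$. For $f\in C_c^\infty(A(\BR))$ put
\[\Phi_n=f*b^{*n},\qquad\hat b(\chi)=\int b(t)\,t^\chi\,dt.\]
Convolution powers were used by Ehrenpreis to build cutoffs with controlled high derivatives. The next lemma is a version of this device for the Toda operators.

\begin{lem}\label{lem:localize}
For $z\in\CZ$ and $d\ge0$, there is a constant $C$ such that $\|L_z^n\Phi_n\|_{d,\,t^{2\rho}}\le C^n$ for all $n\ge1$.
\end{lem}

\begin{proof}
The letters $C$ and $c$ denote positive constants independent of $n$. On the support of $\Phi_n$ we have $|\log|t||\le Cn$ and $|\alpha_i(t)|\gg e^{cn}$. So it suffices to bound supremum norms. A derivative of order $O(n)$ can be distributed over the factors of $\Phi_n$ so that each factor receives $O(1)$ derivatives. Hence all such derivatives of $\Phi_n$ are at most $C^n$.

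Write $L_z$ as a finite sum of terms $t^{-\gamma}\partial$ on each component of $A(\BR)$, where $\gamma\in\BZ_{\ge0}\Delta$ and $\partial$ has constant coefficients. Then $L_z^n$ is a sum of at most $C^n$ words. Take a word in which exactly $r$ letters have $\gamma\ne0$, and move the functions $t^{-\gamma}$ to the left. This shifts each of the $O(n)$ first order derivatives by a scalar of size $O(r)$. The word, followed by at most $d$ further derivatives, therefore contributes at most
\[C^n(1+r)^{Cn}e^{-cnr}=\bigl(C(1+r)^Ce^{-cr}\bigr)^n.\]
The expression in brackets is bounded uniformly in $r\ge0$.
\end{proof}

\subsection{The converse}

\begin{proof}[Proof of $\LS(\mu)\Rightarrow\Ram(\mu)$]
Let $\pi$ be generic discrete and let $p$ be a good prime for $\pi$. Choose $\psi$, $q$ and $K_f$, with $p\nmid q$, such that some $K_f$-fixed vector of $\pi$ has a nonzero Whittaker coefficient. Fix a dominant cocharacter $\kappa$ and put $T=T_{\kappa(p)}$. This is a normal operator. Let $y_0$ be its eigenvalue on $\pi^{K_f}$. We shall prove that
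\begin{equation}\label{eq:goal}
|y_0|\,e^{s\sigma(\pi_\infty,\lambda)}\le\dim V_\kappa\cdot p^{\langle\mu,\kappa\rangle}\,e^{s\langle\mu,\lambda\rangle}\qquad\text{for every }s>0.
\end{equation}

\medskip\noindent{\bf (Step 1) The discrete part.}
Apply $\LS(\mu)$ to the finitely many functions $e(\cdot\,m_q^{-1})$. By Lemma~\ref{lem:identity}, the uniform boundedness principle and a partition of unity, for each $\varepsilon>0$ and each compact $C$ there is a $d$ such that
\[\CK_{T_m}(\Phi)\ll m^{\mu+\varepsilon\rho}\,\|\Phi\|_{d,\,t^{\mu+\varepsilon\rho}}\]
for all $\Phi$ supported in $CA^+$. The contribution of $\CH_{\rm cont}$ satisfies the same bound, by \eqref{eq:cont}, the assumption on the $G_I$ and Proposition~\ref{prop:norm}. Hence so does the contribution of $\CH_{\rm disc}$.

Let $P$ be the projection to $\CH_{\rm disc}$. Decomposing $V_\kappa^{\otimes n}$ writes $T^n$ as a sum of at most $(\dim V_\kappa)^n$ operators $T_{\kappa'(p)}$ with $\kappa'\le n\kappa$. In the norm of $\Phi_n$ we let all derivatives fall on $f$. This gives
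\begin{equation}\label{eq:upper}
\CK_{T^nP}(\Phi_n)\ll\Lambda^n,\qquad
\Lambda=\dim V_\kappa\cdot p^{\langle\mu+\varepsilon\rho,\kappa\rangle}\max_{t\in\operatorname{supp}b}t^{\mu+\varepsilon\rho}\ \ge1.
\end{equation}

Decompose $\CH_{\rm disc}^{K_f}$ into the subspaces which are $\tau$-isotypic for $G(\BR)$ and on which $T$ acts by a scalar $y$. Let $P_{\tau,y}$ be the projections. Uniqueness of Whittaker vectors gives
\[\CK_{P_{\tau,y}}=w_{\tau,y}J_\tau,\qquad w_{\tau,y}\ge0,\]
and $w_{\pi_\infty,y_0}>0$ by the choice of $K_f$. Only finitely many pairs $(\tau,y)$ occur with $\chi_\tau$ in a given bounded set. Indeed, the lowest $K$-types of such $\tau$ form a finite set, and \cite{BG83} applies to each of them.

\medskip\noindent{\bf (Step 2) An exponent which survives.}
By \eqref{eq:bounded}, each $\chi$ is an exponent of only finitely many of the functions $j_\tau$ that occur. So the polynomials
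\[p_{y,\chi}=\sum_\tau w_{\tau,y}\,p_{\tau,\chi}\]
are defined on each component of $A(\BR)$.

All exponents of a given $j_\tau$ have imaginary parts of the same norm; call it $n(\tau)$. Consider the $\tau$ with $w_{\tau,y_0}>0$ and $n(\tau)=n(\pi_\infty)$ for which $j_\tau$ has an exponent with $\operatorname{Re}\langle\chi,\lambda\rangle\ge\sigma(\pi_\infty,\lambda)$. This set is finite by \eqref{eq:bounded}, and it contains $\pi_\infty$ by Lemma~\ref{lem:bessel}. Applying Lemma~\ref{lem:bessel} to the whole set gives an exponent $\chi_0$, which no $j_\tau$ with $w_{\tau,y_0}>0$ outside the set can have. Thus
\begin{equation}\label{eq:chi0}
p_{y_0,\chi_0}\ne0,\qquad\operatorname{Re}\langle\chi_0,\lambda\rangle\ge\sigma(\pi_\infty,\lambda).
\end{equation}
Choose $f$ with $\int f(t)\,p_{y_0,\chi_0}(\log|t|)\,t^{\chi_0}dt\ne0$.

We may assume that $y_0\ne0$. Take $b$ supported in a small neighbourhood of $a_s$, so that $\hat b(\chi_0)\ne0$. Translating $b$ by $u$ multiplies $\hat b(\chi)$ by $u^\chi$. There are countably many pairs $(y,\chi)$. So after a small generic translation,
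\begin{equation}\label{eq:distinct}
y\,\hat b(\chi)\ne y_0\,\hat b(\chi_0)\qquad\text{whenever }(y,\chi)\ne(y_0,\chi_0).
\end{equation}

\medskip\noindent{\bf (Step 3) Removing the tail.}
Let $z_1,\dots,z_l$ generate $\CZ$, and let $M>0$. Let $P_i$ be the sum of the $P_{\tau,y}$ for which $i$ is the first index with $|\chi_\tau(z_i)|>M$. The operator $z_i^{-1}P_i$ commutes with $G(\BR)$ and has norm at most $M^{-1}$. By Proposition~\ref{prop:norm} and Lemma~\ref{lem:localize},
\[\CK_{T^nP_i}(\Phi_n)=\CK_{T^nz_i^{-n}P_i}(L_{z_i}^n\Phi_n)\ll\bigl(C\|T\|/M\bigr)^n,\]
where $C$ does not depend on $M$. We fix $M$ so large that this is $O(1)$, and that no $\tau$ having $\chi_0$ as an exponent is discarded.

Finitely many pairs $(\tau,y)$ remain. For these we insert \eqref{eq:expansion}, truncated so far out that the remainder contributes $O(1)$. For a polynomial $p$ and $\hat b(\chi)\ne0$, the integral $\int\Phi_n(t)p(\log|t|)t^\chi dt$ is $\hat b(\chi)^n$ times a polynomial in $n$. If $\hat b(\chi)=0$, it vanishes for large $n$. Hence
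\[\CK_{T^nP}(\Phi_n)=\sum_{(y,\chi)}Q_{y,\chi}(n)\,\bigl(y\,\hat b(\chi)\bigr)^n+O(1),\]
where the sum is finite and the $Q_{y,\chi}$ are polynomials. The choice of $f$ gives $Q_{y_0,\chi_0}(0)\ne0$. By \eqref{eq:distinct}, the generating series of the finite sum has a pole at $(y_0\hat b(\chi_0))^{-1}$. So \eqref{eq:upper} forces $|y_0\hat b(\chi_0)|\le\Lambda$. Shrinking the support of $b$ to $a_s$, letting $\varepsilon\to0$ and using \eqref{eq:chi0}, we obtain \eqref{eq:goal}.

\medskip\noindent{\bf (Step 4) Conclusion.}
For $\kappa=0$ we have $y_0=1$, and \eqref{eq:goal} says that $\sigma(\pi_\infty,\lambda)\le\langle\mu,\lambda\rangle$. Since $\lambda$ is arbitrary, $\nu(\pi_\infty)\le\mu$. This case uses only $m=1$ and the real place, so it also proves $\LS_\infty(\mu)\Rightarrow\Ram_\infty(\mu)$.

Let $g_p$ be the Satake parameter of $\pi_p$. Letting $s\to0$ in \eqref{eq:goal} gives
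\[|\operatorname{tr}V_\kappa(g_p)|\le\dim V_\kappa\cdot p^{\langle\mu,\kappa\rangle}\qquad\text{for all }\kappa.\]
By the Weyl character formula, the orbit sum $\sum_w(nw\kappa)(g_p)$ is a signed sum of at most $|W|$ characters with highest weights $\le n\kappa$. It is therefore $O(n^Cp^{n\langle\mu,\kappa\rangle})$. A power sum can satisfy this bound only if $|(w\kappa)(g_p)|\le p^{\langle\mu,\kappa\rangle}$ for all $w$. Thus $\nu(\pi_p)\le\mu$, and Theorem~\ref{thm:main} is proved.
\end{proof}

\section{Stevens' trick and bilinear forms}

\subsection{Local sums}

We may assume that $\phi$ is factorizable, so that $\Kl(t)=\prod_p\Kl_p(t)$. Fix $p$ and write
\[t=t_rs,\qquad t_r=\prod_h\alpha_h^\vee(p^{r_h}),\quad s\in A(\BZ_p).\]
Thus $r_h=v_p(c_h)$. If $\Kl_p(t)\ne0$, the $r_h$ are nonnegative for $p\nmid q$ and bounded below for $p\mid q$. Put $|r|=\sum r_h$. We write $\lesssim$ for an inequality up to a factor $C(2+\sum|r_h|)^C$, with $C$ independent of $p$ and $r$. The product of these factors over the primes dividing $q$ or one of the moduli is $O(Y^\varepsilon)$. The \emph{depth} of $u\in\BQ_p$ is $\max\{0,-v_p(u)\}$.

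\begin{lem}\label{lem:local}
Let $p\nmid q$. There is a finite set $\mathcal X_r$, with $|\mathcal X_r|\lesssim p^{|r|}$, such that
\begin{equation}\label{eq:stevens}
\Kl_p(t_rs)=\sum_{\mathbf x\in\mathcal X_r}\ \prod_{h=1}^lk_{\mathbf x,h}(\alpha_h(s)).
\end{equation}
Here $k_{\mathbf x,h}$ is a function on $(\BZ/p^{\delta_h})^\times$ with $0\le\delta_h=\delta_h(\mathbf x)\le r_h$, and:
\begin{enumerate}
\item $k_{\mathbf x,h}\ll p^{-\delta_h/2}$;
\item $\bigl|\sum_{z\bmod p^{\delta_h}}k_{\mathbf x,h}(z)\chi(z)\bigr|\le2$ for every multiplicative character $\chi$;
\item if $r\ne0$, the number of $\mathbf x$ with $\delta_1=\dots=\delta_l=0$ is $\lesssim p^{|r|-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal X_r$ be the Kloosterman set $N(\BZ_p)\backslash(N\dot w_0t_rN\cap G(\BZ_p))/N(\BZ_p)$. Its size is bounded in \cite{DR98}. For $\mathbf x=n\dot w_0t_rn'$, let $u_h'$ be the $\alpha_h$-coordinate of $n'$ and $u_h$ the $(-w_0\alpha_h)$-coordinate of $n$. We normalize these by units so that $\psi$ is the standard character $\psi_p$ of the sum of the simple coordinates. The numbers $p^{r_h}u_h$ and $p^{r_h}u'_h$ are, up to units, matrix coefficients of $\mathbf x$ in the representation of highest weight $\omega_h$. So they are integral. Let $\delta_h\le r_h$ be the larger of the depths of $u_h$ and $u_h'$.

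Moving $s$ to the right gives $\Kl_p(t_rs)=\sum_{\mathbf x}\prod_h\psi_p(u_h+\alpha_h(s)^{-1}u'_h)$. The $\BZ_p$-points of the adjoint torus act on $\mathcal X_r$, by conjugating $\dot w_0^{-1}\mathbf x$. They send $(u_h,u'_h)$ to $(v_h^{-1}u_h,v_hu'_h)$, with independent units $v_h$. Averaging over this action gives \eqref{eq:stevens} with
\[k_{\mathbf x,h}(z)=\frac1{\varphi(p^{\delta_h})}\sum_{v\in(\BZ/p^{\delta_h})^\times}\psi_p(v^{-1}u_h+vz^{-1}u'_h).\]
Assertion (1) is the bound of Weil and Sali\'e. The sum in (2) is a product of two Gauss sums divided by $\varphi(p^{\delta_h})$. If the two depths agree, each Gauss sum is at most $p^{\delta_h/2}$. If they differ, the product vanishes unless $\delta_h=1$ and $\chi$ is trivial, and then it equals $-\varphi(p)$. This proves (2).

For (3) we use the Casselman--Shalika formula, in the spirit of \cite{CCLY26}. The map $\mathbf x\mapsto n'$ identifies $\mathcal X_r$ with the set of $n'\in N/N(\BZ_p)$ such that $\dot w_0t_rn'\in N\,G(\BZ_p)$. The number of points with all $u'_h$ integral is
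\[\int_{\BZ_p^l}E_r(\mathbf v)\,d\mathbf v,\qquad E_r(\mathbf v)=\sum_{\mathbf x\in\mathcal X_r}\psi_p\Bigl(\sum_hv_hu'_h\Bigr).\]
If all $v_h$ are units, then by \cite{CS80}
\[\sum_rE_r(\mathbf v)\,p^{-|r|}\,z^{\sum r_h\alpha_h^\vee}=\prod_{\alpha>0}(1-p^{-1}z^{\alpha^\vee}),\]
so $E_r(\mathbf v)\ll p^{|r|-1}$ for $r\ne0$. The other $\mathbf v$ form a set of measure at most $l/p$, on which we use $|E_r|\le|\mathcal X_r|$.
\end{proof}

For $p\mid q$ we do not average. The measure of the set of $(n,n')$ with $\phi_p(n\dot w_0t_rn's)\ne0$ is $\lesssim p^{|r|}$. Indeed, the support of $\phi_p$ lies in finitely many cosets $Nt'G(\BZ_p)$, and for fixed $n'$ the variable $n$ runs over a set of bounded measure. Restrict $s$ to a coset of an open subgroup under which $\phi_p$ is invariant. Then \eqref{eq:stevens} holds with bounded coefficients, where each $k_{\mathbf x,h}$ is an additive character of $z^{-1}$ of conductor $p^{\delta_h}$, and $\delta_h\le r_h+O(1)$. In place of (1) and (2) we have
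\begin{equation}\label{eq:ramified}
|k_{\mathbf x,h}|=1,\qquad\Bigl|\sum_{z\bmod p^{\delta_h}}k_{\mathbf x,h}(z)\chi(z)\Bigr|\le p^{\delta_h/2}.
\end{equation}

We shall use the following consequence of Rankin's trick. If $\mathbf c$ runs over the tuples of moduli of size $O(Y)$, and $\operatorname{rad}\mathbf c$ is the product of the primes dividing some entry, then
\begin{equation}\label{eq:rankin}
\sum_{\mathbf c}(\operatorname{rad}\mathbf c)^{-1}\ll Y^\varepsilon.
\end{equation}

\begin{lem}[The Weil bound on average]\label{lem:weil}
We have $\sum_{|c_h|\ll X_h}|\Kl(t)|\,t^{-\rho}\ll Y^{1/2+\varepsilon}$.
\end{lem}

\begin{proof}
For $r\ne0$ one has $p^{-|r|}\Kl_p(t)\lesssim p^{|r|/2-1}$. This is the trivial bound if $|r|\ge2$ or $p\mid q$, and the Weil bound if $|r|=1$ and $p\nmid q$. So each term is $O(Y^{1/2+\varepsilon}/\operatorname{rad}\mathbf c)$, and \eqref{eq:rankin} applies.
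\end{proof}

\subsection{The bilinear form}

\begin{proof}[Proof of Theorem~\ref{thm:bilinear}]
Fix the moduli $c_h$ with $h\ne i,k$. Let $\mathcal P$ be the set of primes dividing $q$ or one of them. Write $c_i=d_ix$ and $c_k=d_ky$, where $d_i,d_k$ are supported on $\mathcal P$ and $x,y$ are positive integers prime to $\mathcal P$. Fix $d_i$ and $d_k$ too, and restrict $x$ and $y$ to residue classes modulo a fixed power of $q$. We estimate the sum over $x$ and $y$.

For $p\notin\mathcal P$, the vector $r$ is supported on the orthogonal roots $\alpha_i,\alpha_k$. By \cite{DR98}, $\mathcal X_r$ is then the Kloosterman set of the corresponding $\SL_2\times\SL_2$. These primes contribute a classical Kloosterman sum of modulus $x$, which does not depend on $y$, times one of modulus $y$, which does not depend on $x$. After division by $x$ and $y$, both sequences have $\ell^2$-norm $O(Y^\varepsilon)$ by the Weil bound.

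For $p\in\mathcal P$, the vector $r$ is fixed, and $s=s_0\,\alpha_i^\vee(x)\,\alpha_k^\vee(y)$ with $s_0$ fixed. The node $j$ is the only common neighbour of $i$ and $k$. So $\alpha_h(s)$ involves at most one of $x$ and $y$ if $h\ne j$, while
\[\alpha_j(s)=\alpha_j(s_0)\,x^{-e}y^{-e'},\qquad e,e'\in\{1,2\}.\]
Choose one term $\mathbf x$ of \eqref{eq:stevens} for each $p\in\mathcal P$. Absorb $\beta_i$, $\beta_k$ and the factors with $h\ne j$ into the two sequences. We are left with
\[\sum_{x\ll X_i/|d_i|}\ \sum_{y\ll X_k/|d_k|}A(x)A'(y)\,\mathsf K(x^{-e}y^{-e'}),\]
where $\mathsf K$ is a function on $(\BZ/D)^\times$ and $D=\prod_{p\in\mathcal P}p^{\delta_j}$.

Expand $\mathsf K$ in multiplicative characters, and apply the Cauchy--Schwarz inequality and orthogonality. The map $\chi\mapsto\chi^2$ has fibres of size $O(D^\varepsilon)$. So the bilinear form is
\[\ll D^\varepsilon\max_\chi\Bigl|\sum_z\mathsf K(z)\chi(z)\Bigr|\,
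\Bigl(1+\frac{X_i}{|d_i|D}\Bigr)^{1/2}\Bigl(1+\frac{X_k}{|d_k|D}\Bigr)^{1/2}\|A\|_2\|A'\|_2.\]
Since $|c_j|\asymp X_j$, we have
\[1+\frac{X_i}{|d_i|D}\ll\Bigl(1+\frac{X_i}{X_j}\Bigr)\prod_{p\in\mathcal P}p^{\max\{0,\,r_j-r_i-\delta_j\}},\]
and similarly for $k$. Now sum over the choices of $\mathbf x$. The sum over $x$ and $y$ in the theorem is
\begin{equation}\label{eq:fixed}
\ll Y^\varepsilon\Bigl(1+\frac{X_i}{X_j}\Bigr)^{1/2}\Bigl(1+\frac{X_k}{X_j}\Bigr)^{1/2}\prod_{p\in\mathcal P}w_p,
\end{equation}
where, for $p\nmid q$, Lemma~\ref{lem:local}(1) and (2) allow us to take
\[w_p=p^{r_j-|r|}\sum_{\mathbf x\in\mathcal X_r}p^{-\frac12\left(\sum_{h\ne j}\delta_h+\min\{r_j,\,r_i+\delta_j\}+\min\{r_j,\,r_k+\delta_j\}\right)}.\]
For $p\mid q$, \eqref{eq:ramified} gives $w_p\lesssim\max_{\delta_j}p^{\delta_j/2+\max\{0,\,r_j-\delta_j\}}\ll p^{r_j}$.

Put $r'=\sum_{h\ne i,j,k}r_h$. We claim that
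\begin{equation}\label{eq:wp}
w_p\lesssim p^{r_j+r'/2-1},\qquad p\in\mathcal P.
\end{equation}
For $p\mid q$ this is clear. Let $p\nmid q$, so that $r_j\ge1$ or $r'\ge1$. The points with all $\delta_h=0$ are covered by Lemma~\ref{lem:local}(3). For the other points it suffices to check that
\[r'+\sum_{h\ne j}\delta_h+\min\{r_j,r_i+\delta_j\}+\min\{r_j,r_k+\delta_j\}\ge2.\]
Recall that $\delta_h\le r_h$.
\begin{itemize}
\item If $\delta_j\ge1$, both minima are positive.
\item If $\delta_h\ge1$ for some $h\ne i,j,k$, then also $r'\ge1$.
\item If $\delta_i\ge1$, then $r_i\ge1$, so either $r'$ or the first minimum is positive. The case $\delta_k\ge1$ is symmetric.
\end{itemize}
This proves \eqref{eq:wp}.

Finally, insert \eqref{eq:wp} into \eqref{eq:fixed} and sum over $d_i$, $d_k$ and the fixed moduli. By \eqref{eq:rankin}, the total is
\[\ll Y^\varepsilon\,(X_i+X_j)^{1/2}(X_j+X_k)^{1/2}\prod_{h\ne i,j,k}X_h^{1/2},\]
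which is the asserted bound.
\end{proof}

\section{Particular groups}

\subsection{The bound \texorpdfstring{$\rho/2$}{rho/2}, and the groups \texorpdfstring{$F_4$, $E_6$, $E_7$, $E_8$}{F4, E6, E7, E8}}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\rho_I$ be the half-sum of the positive roots of $G_I$. Then $2\rho_I$ is the neutral element of an $\mathfrak{sl}_2$-triple in the dual Lie algebra, and the corresponding nilpotent orbit is not regular if $I\ne\Delta$.

If one nilpotent orbit lies in the closure of another, their dominant neutral elements satisfy $h'\le h$. Indeed, the largest Jordan block in $V_\kappa$ has size $1+\langle h,\kappa\rangle$, and this size cannot increase under specialization. In particular $\rho_I\in\conv(W\rho)$. Lemma~\ref{lem:weil} gives $\LS_\infty(\rho/2)$ for every $G$. By Theorem~\ref{thm:main} and induction on the rank, $\Ram_\infty(\rho/2)$ holds for every $G$.

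Now take $(i,j,k)=(4,3,2)$ for $F_4$, and $(i,j,k)=(6,5,4)$ for $E_6,E_7,E_8$. The inverse Cartan matrices show that $\omega_i\le\omega_j\le\omega_k$. So $X_i\le X_j\le X_k$ for $a\in A^+$. After separating the variables in $f$ by Mellin inversion, Theorem~\ref{thm:bilinear} gives
\[\CL(a,1)\ll Y^{1/2+\varepsilon}X_i^{-1/2}.\]
This is $\LS_\infty(\mu)$ for the dominant weight $\mu=\frac12(\rho-\omega_i)$.

In each of the four cases, the subregular orbit of the dual Lie algebra has neutral element $2(\rho-\omega_k)$. Its closure contains all nonregular nilpotent orbits. Hence $\rho_I/2\in\conv(W\mu)$ for $I\ne\Delta$. By the first part, the assumption of Theorem~\ref{thm:main} holds at the real place, and we obtain $\Ram_\infty(\mu)$.
\end{proof}

\subsection{\texorpdfstring{$\Sp_{2n}$}{Sp2n}}

\begin{proof}[Proof of Theorem~\ref{thm:SpG2} for $\Sp_{2n}$]
Each $G_I$ is a product of groups $\SL_k$ and $\Sp_{2k}$ with $k\le n$. A generic discrete representation of $\SL_k$ comes from a cuspidal representation of $\GL_k$, since the residual spectrum of $\GL_k$ is not generic \cite{MW89}. A generic discrete representation of $\Sp_{2k}$ has generic unramified components, so its Arthur parameter is trivial on $\SL_2$ \cite{Sha11}. It therefore transfers, at every place, to an isobaric sum of unitary cuspidal representations of total degree $2k+1$ \cite{Art13}.

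By the bounds of Luo, Rudnick and Sarnak \cite{LRS99}, in the form given by M\"uller and Speh \cite{MS04}, all standard coordinates of the exponents are at most $\vartheta$ in absolute value. In other words, the exponents lie in $\conv(W\vartheta\omega_n)$. Theorem~\ref{thm:main} gives $\LS(\vartheta\omega_n)$, and $Y\le X_n^n$ in the Linnik range.
\end{proof}

\subsection{\texorpdfstring{$G_2$}{G2}}

Let $\alpha=\alpha_1$ be the short simple root and $\beta=\alpha_2$ the long one. Then
\[\omega_1=2\alpha+\beta,\qquad\omega_2=3\alpha+2\beta,\qquad\rho=5\alpha+3\beta.\]

\begin{lem}\label{lem:dirac}
Let $\tau$ be an irreducible unitary generic representation of $G_2(\BR)$ with $\nu(\tau)$ regular. Then $\nu(\tau)\le\frac23\omega_2$.
\end{lem}

\begin{proof}
By \cite{Vog78}, $\tau$ equals its standard module. Since $\nu(\tau)$ is regular, this is a principal series induced from $B(\BR)$. As $\tau$ is Hermitian and $w_0=-1$, the continuous parameter is real and equal to $\nu(\tau)$.

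The half-sum of the positive roots of $K\simeq\SO(4)$ is $\rho_c=\frac12(\alpha+\omega_2)=\omega_1$. Let $\Sigma$ be the spin module of $\fg/\mathfrak k$. Because $\rho-\rho_c$ is in the root lattice, $\Sigma$ is a representation of $K$. Every nontrivial element of $A(\BR)\cap K$ has the eigenvalue $-1$ on $\fg/\mathfrak k$, so its trace on $\Sigma$ is zero. Hence every character of $A(\BR)\cap K$ occurs in $\Sigma$.

By Frobenius reciprocity, $\tau\otimes\Sigma$ contains the trivial $K$-type. Parthasarathy's Dirac inequality \cite[Chapter II]{BW00} then gives $|\nu(\tau)|\le|\rho_c|=|\omega_1|$. If $\nu(\tau)=x\alpha+y\beta$, this implies $x\le2$ and $y\le2/\sqrt3<4/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SpG2} for $G_2$]
By Theorem~\ref{thm:gap} and \eqref{eq:cont}, every real exponent $\nu$ of $\CH$ satisfies $\nu\le\rho/2$. If $\nu$ is singular, then either $\nu=s\omega_1$ with $s\le5/4$, or $\nu=s\omega_2$ with $s\le3/4$. The exponents of $\CH_{\rm cont}$ are multiples of roots, and hence singular. So a regular $\nu$ belongs to a generic discrete representation, and $\nu\le\frac23\omega_2$ by Lemma~\ref{lem:dirac}. Therefore
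\[e^{\theta(a)}\le\max\bigl\{X_1^{5/4},X_2^{3/4}\bigr\},\qquad a\in A^+,\]
for $\CH'=\CH$. Lemma~\ref{lem:identity} and Proposition~\ref{prop:norm} complete the proof.
\end{proof}

\end{document}
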